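\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\HH{\mathcal{H}}
\newcommand\EE{\mathcal{E}}
\DeclareMathOperator{\lk}{lk}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}

\title{Untangling systems of noncrossing curves in $3$-space\\ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a finite graph $G$ and a list of systems of curves in $G$. Each system consists of pairwise disjoint cycles, while cycles from different systems may overlap. We ask whether $G$ has an embedding in $\R^3$ in which every listed system is a trivial link. If the list consists of all pairs of disjoint cycles, or of all single cycles, this is the question of linkless, respectively knotless, embeddability, and both are decidable.

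We prove that for general lists the question is undecidable. This holds even if every system is a pair of cycles, even if every system is a single cycle, and even if the number of systems is bounded by an absolute constant. Hence no computable function bounds the number of crossings needed to draw such an embedding. We also prove that it is undecidable whether a compact $3$-manifold can be embedded in $\R^3$ so that all linking numbers between two given systems of curves vanish.

The proofs are reductions from Hilbert's tenth problem. They use closed braids, Milnor's triple linking number, and integral versions of the Conway--Gordon theorem.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $G$ be a finite simple graph. A \emph{system of curves} in $G$ is a set of pairwise vertex-disjoint cycles. An embedding of $G$ in $\R^3$ turns every system into a link. The link is \emph{trivial} if its components bound pairwise disjoint embedded disks; the disks may meet the rest of $G$. All maps in this paper are piecewise linear, and we pass freely between $\R^3$ and $S^3$. Once an embedding is fixed, we do not distinguish a cycle from its image.

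We study the following problem. We are given $G$ and a list $\LL$ of systems of curves in $G$. An embedding of $G$ \emph{untangles} $\LL$ if it makes every system in $\LL$ a trivial link. We would like to decide whether such an embedding exists and, if it does, to know how complicated it has to be.

A single system can always be untangled; the difficulty comes from edges shared by several systems. For example, $K_6$ has ten pairs of disjoint triangles. Any nine of them can be untangled, but all ten cannot, since the sum of their linking numbers is odd in every embedding \cite{CG,Sachs}. Obstructions of this kind are linear. A crossing change between two edges changes the linking numbers by amounts that depend only on the two edges and on the sign of the crossing. So whether the listed pairs can be given linking number zero is a question about a system of linear equations over $\Z$. We will see that asking for trivial links is a very different matter.

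\heading{The results. }
Our main result is the following.

\begin{theorem}\label{t:main}
There is no algorithm that decides, for a given graph $G$ and list $\LL$, whether some embedding of $G$ in $\R^3$ untangles $\LL$. This remains true under any one of the following restrictions:
\begin{enumerate}
\item[\rm(i)] every system in $\LL$ consists of two cycles;
\item[\rm(ii)] every system in $\LL$ consists of one cycle;
\item[\rm(iii)] $\LL$ has at most $k_0$ systems, where $k_0$ is a suitable absolute constant.
\end{enumerate}
\end{theorem}

A graph has finitely many diagrams with a given number of crossings, and triviality of a link is decidable (see \cite{HLP}). So we obtain:

\begin{corollary}\label{c:nobound}
There is no computable function $f$ such that every list that can be untangled, in a graph with $n$ edges, can be untangled by an embedding that has a diagram with at most $f(n)$ crossings.
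\end{corollary}

In fact, the untangling embeddings can carry any recursively enumerable set.

\begin{theorem}\label{t:re}
For every recursively enumerable set $S$ of nonnegative integers there are a graph $G$, a list $\LL$ of pairs of disjoint cycles, and two disjoint cycles $\alpha,\beta$ in $G$ such that $S$ is the set of values of $|\lk(\alpha,\beta)|$ over all embeddings that untangle $\LL$.
\end{theorem}

If the graph is replaced with a $3$-manifold, then two systems suffice, and so do linking numbers.

\begin{theorem}\label{t:manifold}
There is no algorithm for the following problem. Given a compact triangulated $3$-manifold $M$ that embeds in $\R^3$, and pairwise disjoint simple closed curves $\alpha_1,\alpha_2,\beta_1,\ldots,\beta_n$ in $M$, decide whether $M$ has an embedding in $\R^3$ with $\lk(\alpha_i,\beta_j)=0$ for all $i$ and $j$.
\end{theorem}

Theorems~\ref{t:main} and~\ref{t:re} are derived from an intermediate problem. A \emph{condition} is a system of at most three cycles together with one of the four types below. Each condition has a \emph{strong} form, which is geometric, and a \emph{weak} form, which follows from it. Here $\bar\mu$ is the triple linking number, recalled in Section~\ref{s:braids}.

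\begin{center}
\begin{tabular}{c|c|l|l}
type & cycles & strong form & weak form\\ \hline
(K) & 1 & trivial knot & trivial knot\\
(Z) & 2 & trivial link & $\lk=0$\\
(H) & 2 & Hopf link & $\lk=\pm1$\\
(T) & 3 & trivial link & all three linking numbers and $\bar\mu$ vanish
\end{tabular}
\end{center}

Let us say that $(\alpha,\beta)$ is a \emph{$z$-coil} if $\alpha$ is unknotted, $\beta$ lies on the boundary of a tubular neighborhood of $\alpha$ and runs once along it, and $|\lk(\alpha,\beta)|=|z|$.

\begin{proposition}[Encoding of equations]\label{p:encode}
Given a finite system $\EE$ of polynomial equations over $\Z$ and one of its variables $z$, one can compute a graph $G$, a set of conditions, and disjoint cycles $\alpha,\beta$ in $G$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For every integer solution of $\EE$, some embedding of $G$ satisfies all conditions strongly and makes $(\alpha,\beta)$ a $z$-coil.
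\item[\rm(ii)] For every embedding of $G$ that satisfies all conditions weakly, $\EE$ has an integer solution with $|z|=|\lk(\alpha,\beta)|$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Elimination of conditions]\label{p:elim}
Given a graph $G$ with $r$ conditions, one can compute a graph $G'$ containing a subdivision of $G$, and a list $\LL$ of $O(r)$ systems in $G'$, with the following properties.
\begin{enumerate}
\item[\rm(i)] Every embedding of $G$ that satisfies all conditions strongly extends to an embedding of $G'$ that untangles $\LL$.
\item[\rm(ii)] Every embedding of $G'$ that untangles $\LL$ satisfies all conditions weakly.
\end{enumerate}
We can require that all systems in $\LL$ have two cycles, or alternatively that all have one cycle.
\end{proposition}

Together, the two propositions turn $\EE$ into a list that can be untangled if and only if $\EE$ has an integer solution. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, every recursively enumerable set is the set of values of one variable over the integer solutions of some $\EE$; in particular, solvability is undecidable. This gives Theorem~\ref{t:re} and parts (i) and (ii) of Theorem~\ref{t:main}. Part (iii) is proved in Section~\ref{s:constant}, and Theorem~\ref{t:manifold} in Section~\ref{s:manifold}. Table~\ref{tab} gives an overview.

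\begin{table}[ht]
\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\begin{enumerate}
\item Express multiplication by commutation in a free group. Let edges of a graph carry the group elements, so that every relation becomes a closed braid (Proposition~\ref{p:encode}; Section~\ref{s:braids}).
\item Force linking number $\pm1$ by a copy of $K_6$. Force $\bar\mu=0$ by joining two of the three cycles with two bands and passing to an infinite cyclic cover (Proposition~\ref{p:elim} for pairs; Section~\ref{s:pairs}).
\item Alternatively, read $\lk$ and $\bar\mu$ from the Conway polynomials of single cycles (Proposition~\ref{p:elim} for single cycles; Section~\ref{s:knots}).
\item Fix $\EE$, and supply the value of $z$ by a quadrangulated torus whose faces form at most nine systems (Section~\ref{s:constant}).
\end{enumerate}
\end{minipage}}
\end{center}
\caption{The steps of the proof of Theorem~\ref{t:main}.}\label{tab}
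\end{table}

\heading{Motivation. }
Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{MSTW} proved that two systems of noncrossing curves on a surface can be untangled by a homeomorphism so that only polynomially many crossings remain; see also Negami \cite{Negami}. This bound is an ingredient of their proof that embeddability of $2$-complexes in $\R^3$ is decidable \cite{emb3}. Similarly, there is a computable bound on the number of crossings needed to draw a graph in the plane when a prescribed set of pairs of edges must not cross, and that problem lies in NP \cite{SSS}. Corollary~\ref{c:nobound} shows that for untangling in $\R^3$ no such bound exists.

Embeddability of complexes in $\R^d$ is undecidable for $d\ge5$ \cite{MTW}. For \emph{simultaneous} embeddings, undecidability already occurs in dimension three.

\begin{corollary}
It is undecidable, given a $2$-complex and $k_0+1$ subcomplexes, whether some piecewise linear map of the complex to $\R^3$ is injective on each of the subcomplexes.
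\end{corollary}

\begin{proof}
In Theorem~\ref{t:main}(iii), attach a new disk to every cycle of every system. The subcomplexes are $G$ and, for each system, the union of its disks.
\end{proof}

A second motivation comes from spatial graph theory. Graphs in which all pairs of disjoint cycles can be untangled were characterized by Robertson, Seymour and Thomas \cite{RST}, and they can be recognized in polynomial time (see \cite{KKM}). Graphs in which all cycles can be unknotted form a minor-closed class, so they too can be recognized in polynomial time, by a nonconstructive argument \cite{FL}. Theorem~\ref{t:main} shows that no algorithm for these two problems extends to prescribed cycles.

More generally, one may prescribe arbitrary knot and link types for cycles of a graph and ask whether an embedding realizes them. This is always possible for the cycles of a $\theta_n$-graph \cite{Kin}, but not for all graphs \cite{MT}. Taniyama and Yasuhara \cite{TY} gave realizability criteria for several specific graphs. By Theorem~\ref{t:main}, the general realization problem, with types prescribed for some of the cycles, is undecidable.

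\heading{Further work. }
The constant $k_0$ given by the proof is large, and we do not know its least possible value. We also do not know whether Theorem~\ref{t:main}(i) holds with ``split'' in place of ``trivial''. The proof uses unknottedness to force a linking number to be $\pm1$ rather than merely odd. Our methods do not address the $O(mn)$ bound on surfaces suggested in \cite{MSTW}.

\section{Equations and Closed Braids}\label{s:braids}

In this section we prove Proposition~\ref{p:encode}. Let $F$ be the free group on $x,y$, and let $\HH=F/[F,[F,F]]$ be the Heisenberg group. For $g$ in $F$ or $\HH$, let $\sigma(g)=(\sigma_x(g),\sigma_y(g))\in\Z^2$ be the vector of exponent sums. In $\HH$, the element $[x,y]$ has infinite order, and $[g,h]=[x,y]^{\det(\sigma(g),\sigma(h))}$. Thus $g$ and $h$ commute in $\HH$ exactly if $\sigma(g)$ and $\sigma(h)$ are linearly dependent.

We use the following classical facts. Two links are \emph{link-homotopic} if they are related by isotopy and by crossing changes of a component with itself.

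\begin{theorem}[Milnor \cite{Milnor}]\label{t:milnor}
Let $a\cup b$ be an oriented link with $\lk(a,b)=0$. There is a homomorphism $\rho\colon\pi_1(S^3\setminus(a\cup b))\to\HH$ that maps chosen meridians of $a$ and $b$ to $x$ and $y$, so that $\sigma(\rho(c))=(\lk(c,a),\lk(c,b))$. If $c$ is a third component and both of these numbers vanish, then $\rho(c)=[x,y]^{\bar\mu(a,b,c)}$ for an integer $\bar\mu(a,b,c)$.

Permuting or reorienting the components changes at most the sign of $\bar\mu$. Ordered oriented three-component links with vanishing linking numbers are classified by $\bar\mu$ up to link homotopy.
\end{theorem}

\subsection{From Integers to Group Elements}

By adding variables, we may assume that every equation of $\EE$ has the form $p=1$, $p+q=r$, or $pq=r$. We translate these into \emph{relations} for unknown group elements. A relation has one of the forms $W=1$, $\sigma_x(W)=0$, and $\sigma_y(W)=0$, where $W$ is a word in the unknowns. The idea of expressing a product by commutation and letter counts is due to B\"uchi and Senger \cite{BS}; for groups, see Ciobanu and Garreta \cite{CiG}.

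We introduce an unknown $d$ and, for every variable $p$, an unknown $u_p$ with the relation $[d,u_p]=1$. The equation $p=1$ is translated to $\sigma_x(u_pd^{-1})=0$, and $p+q=r$ to $\sigma_x(u_pu_qu_r^{-1})=0$. For every equation $pq=r$ we introduce new unknowns $v,w$ and the relations
\[
[v,w]=1,\qquad
\sigma_x(vd^{-1})=\sigma_y(vu_q^{-1})=\sigma_x(wu_p^{-1})=\sigma_y(wu_r^{-1})=0 .
\]

\begin{lemma}\label{l:algebra}
Every integer solution of $\EE$ yields a solution of the relations in $F$ with $d=xy$ and $u_p=d^{\,p}$ for all variables $p$. Conversely, for every solution of the relations in $\HH$ with $\sigma(d)=(1,1)$, the numbers $p:=\sigma_x(u_p)$ solve $\EE$.
\end{lemma}

\begin{proof}
For the first claim, take $v=xy^q$ and $w=v^p$. For the second, $[d,u_p]=1$ gives $\sigma(u_p)=(p,p)$, and the linear equations clearly hold. For an equation $pq=r$ we have $\sigma(v)=(1,q)$ and $\sigma(w)=(p,r)$. These vectors are linearly dependent, and so $r=pq$.
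\end{proof}

We need the relations in a special form. With the unknowns numbered as $g_1,\ldots,g_N$, call a word \emph{increasing} if it is $g_{i_1}g_{i_2}\cdots g_{i_\ell}$ with $i_1<i_2<\cdots<i_\ell$ and $\ell\ge1$.

We can make all words increasing as follows. First, for every unknown $g$ we append a new unknown $\bar g$ with the relation $g\bar g=1$. Then, for each original relation, whose word $W$ has length $\ell$, say, we append new unknowns $h_1,\ldots,h_\ell$ in this order and replace $W$ with $h_1\cdots h_\ell$. We add the relation $\bar gh_j=1$ if the $j$th letter of $W$ is $g$, and $gh_j=1$ if it is $g^{-1}$. This does not change the possible values of the original unknowns, in $F$ or in $\HH$.

\subsection{From Group Elements to Curves}

\begin{proof}[Proof of Proposition~\ref{p:encode}]
The graph $G$ has three components. Two of them are triangles $a$ and $b$. The third has vertices $o,s_1,t_1,\ldots,s_N,t_N$, the edges $os_i$, $s_it_i$, $t_io$ for all $i$, and the edges $t_is_j$ for all $i<j$. An increasing word $W=g_{i_1}\cdots g_{i_\ell}$ determines the cycle
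\[
C_W=o\,s_{i_1}t_{i_1}\,s_{i_2}t_{i_2}\cdots s_{i_\ell}t_{i_\ell}\,o .
\]
We impose these conditions:
\begin{itemize}
\item (Z) on $(a,b)$, and (T) on $a$, $b$ and the triangle $o\,t_is_j$, for all $i<j$;
\item (H) on $(a,C_d)$ and on $(b,C_d)$;
\item (T) on $(a,b,C_W)$ for every relation $W=1$;
\item (Z) on $(a,C_W)$ for every relation $\sigma_x(W)=0$, and on $(b,C_W)$ for every relation $\sigma_y(W)=0$.
\end{itemize}
We put $\alpha=a$ and $\beta=C_{u_z}$.

To prove (ii), consider an embedding that satisfies the conditions weakly. We orient $a$ and $b$ so that both have linking number $+1$ with $C_d$. Let $\rho$ be as in Theorem~\ref{t:milnor}, with base point $o$, and give $g_i$ the value $\rho(C_{g_i})$. Every triangle $o\,t_is_j$ is mapped to $1$ by $\rho$. Therefore $\rho(C_W)$ is the value of $W$ for every increasing word $W$. The conditions now say that all relations hold in $\HH$ and that $\sigma(d)=(1,1)$. Lemma~\ref{l:algebra} gives a solution of $\EE$ with $z=\sigma_x(u_z)=\lk(\alpha,\beta)$.

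To prove (i), take the solution in $F$ provided by Lemma~\ref{l:algebra}. Let $D\times S^1\subset\R^3$ be a solid torus of revolution, where $D$ is a disk and $S^1=\R/(2N+1)\Z$. Any finite set of circles $\{P\}\times S^1$ is a trivial link. We choose three interior points $P_a,P_b,P_0$ of $D$ and identify $F$ with $\pi_1(D\setminus\{P_a,P_b\},P_0)$, where $x$ goes around $P_a$ and $y$ around $P_b$. We embed $a$ as $\{P_a\}\times S^1$ and $b$ as $\{P_b\}\times S^1$, and we put
\[
o=(P_0,0),\qquad s_i=(P_0,2i-1),\qquad t_i=(P_0,2i).
\]
Along each of the edges $os_i$, $s_it_i$, $t_is_j$ and $t_io$, traversed in the direction written, we let the $S^1$-coordinate increase strictly, by less than a full turn. Along $s_it_i$, the $D$-coordinate traces a loop representing $g_i$. Along all other edges it stays in a small disk around $P_0$. For generic choices of the $D$-coordinates this is an embedding.

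Every cycle $C_W$, and every triangle $o\,t_is_j$, makes exactly one monotone turn around $S^1$. So it is the graph of a map $S^1\to D\setminus\{P_a,P_b\}$. This map represents the value of $W$ in the first case, and $1$ in the second. A homotopy of the map is an isotopy of its graph in the complement of $a\cup b$. Hence, if the map represents $1$, the cycle forms a trivial link with $a$ and $b$.

For a link $a\cup C_W$ the homotopy may cross $P_b$, so the link type depends only on $\sigma_x(W)$. The link is a $\sigma_x(W)$-coil. It is trivial if $\sigma_x(W)=0$ and a Hopf link if $\sigma_x(W)=1$. The same holds for $b$ and $\sigma_y$. So all conditions hold strongly, and $(\alpha,\beta)$ is a $z$-coil.
\end{proof}

\section{Reducing to Pairs of Cycles}\label{s:pairs}

Here we prove Proposition~\ref{p:elim} for lists of pairs. We begin with a framework that is also used in the next section.

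\subsection{Gadgets}

A \emph{gadget} for a condition is a graph containing subdivisions of the cycles of the condition, together with a list of systems and a set of \emph{auxiliary conditions} in this graph. We require two properties.
\begin{enumerate}
\item[(G1)] Every embedding of the cycles that satisfies the condition strongly extends to an embedding of the gadget that untangles its list and satisfies its auxiliary conditions strongly.
\item[(G2)] If an embedding of the gadget untangles its list and satisfies its auxiliary conditions weakly, then it satisfies the original condition weakly.
\end{enumerate}

Suppose that we have a gadget for each of the four types, and that the types can be ordered so that each gadget has auxiliary conditions of earlier types only. Then Proposition~\ref{p:elim} follows. We repeatedly replace a condition with its gadget, glued to the graph along the cycles of the condition and otherwise disjoint from it. Each original condition gives rise to $O(1)$ systems, and (ii) follows from (G2).

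For (i), we embed each gadget by (G1), disregarding the rest of the graph. A small generic perturbation of the new part then removes its intersections with the rest of the graph. The gadget by itself was embedded, so the perturbation changes none of its link types.

To check (G1), it suffices to exhibit one suitable embedding of the gadget. This is because of the following standard fact. Suppose that two links are both trivial, or that each is the split union of a Hopf link and a (possibly empty) trivial link. Then every homeomorphism between the two links that matches the Hopf links extends to a homeomorphism of $S^3$, possibly reversing orientation.

For lists of pairs, the gadget for (Z) simply lists the pair. The gadget for (K) adds a disjoint triangle and lists it together with the given cycle.

\subsection{Hopf Links}

Let $a_2(K)$ denote the coefficient of the quadratic term of the Conway polynomial of a knot $K$. It vanishes for the trivial knot.

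\begin{theorem}[Nikkuni \cite{Nik}]\label{t:nik}
For every embedding of $K_6$,
\[
\sum_{\{c,c'\}}\lk(c,c')^2=1+2\sum_{|c|=6}a_2(c)-2\sum_{|c|=5}a_2(c),
\]
where the first sum is over the ten pairs of disjoint triangles, and the other two are over the cycles of length six and five, respectively.
\end{theorem}

There is an embedding of $K_6$ in which all cycles are unknotted, one pair of triangles is a Hopf link, and the other nine pairs are trivial links (see, e.g., \cite{HJ}). We call it \emph{standard}.

\begin{lemma}\label{l:hopf}
There is a gadget for {\rm(H)} with an empty list and with auxiliary conditions of types {\rm(K)} and {\rm(Z)}.
\end{lemma}

\begin{proof}
Choose three vertices on each of the two cycles, and join each vertex of the first triple to each vertex of the second by a new path. This gives a subdivision of $K_6$ in which the given cycles are two disjoint triangles. Impose (K) on all of its cycles and (Z) on the other nine pairs of triangles. The standard embedding gives (G1), and Theorem~\ref{t:nik} gives (G2).
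\end{proof}

\subsection{Triples}

The Borromean rings have $\bar\mu=\pm1$, although every two of them form a trivial link. To detect $\bar\mu$ by pairs, we fuse two of the components and use linking numbers in the infinite cyclic cover of the complement of the third. Such linking numbers go back to Kojima and Yamasaki \cite{KY}.

\begin{lemma}\label{l:triple}
There is a gadget for {\rm(T)} whose list consists of pairs and which has one auxiliary condition, of type {\rm(H)}.
\end{lemma}

\begin{proof}
Let the cycles be $a,b,c$. We describe the gadget together with an embedding. In a plane, take two disjoint disks with boundaries $a$ and $b$, and join them by two disjoint rectangular bands, so that the union is an annulus. Let $q_1,q_2$ be the boundaries of the bands, and let $\delta$ be one of the boundary cycles of the annulus. Let $c$ be a small circle in space that encircles the second band. The gadget is the graph $a\cup b\cup q_1\cup q_2\cup c$.

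Put $\Gamma_i=a\cup q_i\cup b$ for $i=1,2$. We list the pair $(a,b)$ and all pairs $(e,c)$, where $e$ is a cycle of $\Gamma_1$ or of $\Gamma_2$. We impose (H) on $(\delta,c)$.

In the embedding just described, $a\cup b\cup c$ is trivial and $\delta\cup c$ is a Hopf link. Each $\Gamma_i$ lies in a planar disk that avoids $c$, namely the union of the two disks and the $i$th band. A thin neighborhood of this disk is a ball that avoids the unknot $c$. So all listed pairs are trivial, and (G1) holds.

For (G2), consider an embedding in which the listed pairs are trivial and $\lk(\delta,c)=\pm1$. The three linking numbers of $a,b,c$ vanish. Since $c$ is unknotted, the infinite cyclic cover of $S^3\setminus c$ is homeomorphic to $\R^3$. Let $\tau$ generate its group of deck transformations.

All cycles of the connected graph $\Gamma_i$ have linking number zero with $c$, so its preimage consists of disjoint copies of $\Gamma_i$. Fix a lift $\tilde a$ of $a$. Let $\tilde\Gamma_i$ be the copy that contains $\tilde a$, and let $\tilde b_i$ be the lift of $b$ in $\tilde\Gamma_i$. The cycle $\delta$ passes from $a$ to $b$ within $\Gamma_1$ and returns within $\Gamma_2$. Hence $\tilde b_2=\tau^k\tilde b_1$ with $k=\pm1$. We define
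\[
\lambda_j=\lk(\tilde a,\tau^j\tilde b_1),\qquad j\in\Z .
\]
We can compute $\lambda_j$ by lifting a disk that is bounded by $a$ and avoids $c$. This shows that only finitely many $\lambda_j$ are nonzero and that $\sum_j\lambda_j=\lk(a,b)=0$.

We claim that all $\lambda_j$ vanish. Fix $i$ and $j\ne0$. Since $\tilde\Gamma_i$ and $\tau^j\tilde\Gamma_i$ are disjoint, we have a bilinear form
\[
B(e,e')=\lk(\tilde e,\tau^j\tilde e')
\]
on $H_1(\Gamma_i;\Z)$, where the lifts are taken in $\tilde\Gamma_i$. If $e$ is a cycle of the graph $\Gamma_i$, then it bounds an embedded disk that avoids $c$. Distinct lifts of this disk are disjoint, and so $B(e,e)=0$.

Orient $a$, $b$ and $q=q_i$ counterclockwise in the planar picture. Then $q$, $a+q$, $b+q$ and $a+b+q$ are all represented by cycles of the graph. Writing $Q(e)=B(e,e)$, we get
\[
B(a,b)+B(b,a)=Q(a+b+q)-Q(a+q)-Q(b+q)+Q(q)=0 .
\]
For $i=1$ and $i=2$, respectively, this reads
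\[
\lambda_j+\lambda_{-j}=0,\qquad \lambda_{k+j}+\lambda_{k-j}=0\qquad(j\neq0).
\]
Since $\sum_j\lambda_j=0$, it follows that $\lambda_0=\lambda_k=0$, so both identities also hold for $j=0$. Then $\lambda_{j+2k}=-\lambda_{-j}=\lambda_j$ for all $j$. A periodic sequence with finite support is zero, which proves the claim.

It remains to compute $\bar\mu$. The link $a\cup c$ is trivial, so its group is free on meridians $x$ of $a$ and $y$ of $c$. The word representing $b$ is read from the intersections of $b$ with two disjoint spanning disks. As $\lk(b,c)=0$, this word is a product of factors $y^jx^{\pm1}y^{-j}$. The sum of the exponents of $x$ over the factors with a given $j$ is the intersection number of $\tilde b_1$ with one lift of the disk bounded by $a$. Up to sign, this is a term of the sequence $\lambda$, so it is zero. All conjugates of $x$ commute in $\HH$, and hence $b$ maps to $1$ in $\HH$. By Theorem~\ref{t:milnor}, $\bar\mu(a,b,c)=0$.
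\end{proof}

With the types ordered as (Z), (K), (H), (T), this proves Proposition~\ref{p:elim} for pairs.

\section{Reducing to Single Cycles}\label{s:knots}

Now we prove Proposition~\ref{p:elim} for lists of single cycles. The types are ordered as (K), (Z), (H), (T). The gadget for (K) lists the cycle, and for (H) we keep Lemma~\ref{l:hopf}. It remains to treat (Z) and (T).

\subsection{Rings}

Let $c_1,\ldots,c_m$ be disjoint cycles. On each $c_i$ we choose two vertices $p_i,q_i$. They divide $c_i$ into two arcs $c_i^0,c_i^1$, both directed from $p_i$ to $q_i$, and we orient $c_i$ as $c_i^1-c_i^0$. We join $q_i$ to $p_{i+1}$ by a new path, with indices modulo $m$. We call the resulting graph the \emph{ring} on $c_1,\ldots,c_m$.

For $\varepsilon\in\{0,1\}^m$, let $K_\varepsilon$ be the cycle formed by the new paths and the arcs $c_i^{\varepsilon_i}$. For an embedded ring we put
\[
\Phi=\sum_\varepsilon(-1)^{\varepsilon_1+\cdots+\varepsilon_m}a_2(K_\varepsilon).
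\]

\begin{lemma}[Taniyama and Yasuhara \cite{TY}; see also Foisy \cite{Foisy}]\label{l:ring4}
For $m=4$ we have $|\Phi|=|\lk(c_1,c_3)\lk(c_2,c_4)|$.
\end{lemma}

This is usually stated with the new paths contracted, which changes neither side. We also need a formula for $m=3$. It may well be known to specialists, and we include a proof.

The proof uses the skein relation $a_2(K_+)-a_2(K_-)=\lk(L,L')$. Here $K_+$ and $K_-$ differ at one crossing, and $L\cup L'$ is obtained by smoothing that crossing. The relation implies that the second difference of $a_2$ with respect to two crossings is $1$ if the passages through them alternate along the knot, and $0$ otherwise. In particular, all third differences vanish.

\begin{lemma}\label{l:ring3}
If $m=3$ and the three linking numbers of $c_1,c_2,c_3$ vanish, then $|\Phi|=|\bar\mu(c_1,c_2,c_3)|$.
\end{lemma}

\begin{proof}
First consider a crossing change that is not between two different cycles $c_i$. Two of the cycles, say $c_2$ and $c_3$, contain neither of the two strands. Fix $\varepsilon_1$. If the corresponding four knots $K_\varepsilon$ do not contain both strands, they do not change. Otherwise, each $a_2(K_\varepsilon)$ changes by $\pm\lk(L_\varepsilon,L'_\varepsilon)$, with a common sign.

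For $i=2,3$, switching $\varepsilon_i$ from $0$ to $1$ adds $c_i$ to one of the $1$-cycles $L_\varepsilon,L'_\varepsilon$, always the same one. So the alternating sum of the four changes is $0$ if $c_2$ and $c_3$ are added to the same $1$-cycle, and $\pm\lk(c_2,c_3)=0$ otherwise. Thus $\Phi$ does not change.

Such crossing changes, together with isotopy, realize every link homotopy of $c_1\cup c_2\cup c_3$ and every rerouting of the new paths. By Theorem~\ref{t:milnor}, $\Phi$ therefore depends only on $\bar\mu$. It suffices to compute it in one example for each value of $\bar\mu$.

Start with a planar ring. By an isotopy, bring parts of $c_1^1,c_2^1,c_3^1$ together as three parallel strands in a ball. For $w\in F$, replace them with the pure braid in which the first two strands are straight and the third traces $w$ around them. Let $\psi(w)$ be the resulting value of $a_2(K_{111})$, and extend $\psi$ linearly to the group ring $\Z F$. We have $\psi(1)=0$.

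For $w=[x,y]^n$, the linking numbers vanish and $\bar\mu=\pm n$, with a sign independent of $n$. Deleting any strand makes this braid trivial. So the other seven knots $K_\varepsilon$ are trivial, and $|\Phi|=|\psi([x,y]^n)|$.

Let $I\subset\Z F$ be the ideal generated by $x-1$ and $y-1$. Each of the braids $x,y$ is undone by one crossing change. Since third differences of $a_2$ vanish, $\psi$ vanishes on $I^3$. Moreover,
\[
[x,y]^n-1\equiv n\bigl((x-1)(y-1)-(y-1)(x-1)\bigr)\pmod{I^3}.
\]
Up to a common sign, $\psi((x-1)(y-1))$ and $\psi((y-1)(x-1))$ are second differences of $a_2$. The two situations differ in the order of the two consecutive passages on the third strand, so the passages alternate in exactly one of them. Hence $\psi([x,y]^n)=\pm n$.
\end{proof}

\subsection{The Two Gadgets}

\begin{lemma}
There is a gadget for {\rm(Z)} whose list consists of single cycles and which has no auxiliary conditions.
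\end{lemma}

\begin{proof}
Let the cycles be $a,b$. Add a disjoint copy of $K_6$. For each of its ten pairs $\{c,c'\}$ of disjoint triangles, add a ring on $a,c,b,c'$, in this order, and list its sixteen cycles $K_\varepsilon$.

In every embedding, some pair has $\lk(c,c')\ne0$, by Theorem~\ref{t:nik}. If the listed cycles are unknotted, Lemma~\ref{l:ring4} then gives $\lk(a,b)=0$. This is (G2).

For (G1), let $a\cup b$ be trivial, and embed $K_6$ in the standard way in a ball disjoint from $a\cup b$. Each link $a\cup c\cup b\cup c'$ is then trivial, or it is the split union of a Hopf link and a trivial link. We can embed the ten rings independently and then perturb them. So we only need one suitable ring for each of these two link types.

For the trivial link we take a planar ring. For the other type, we draw $K_{0000}$ as a circle in the plane, the remaining arcs of $a$ and $b$ outside it, and the remaining arcs of $c$ and $c'$ inside it, hooked once. This diagram has only two crossings, so all of its cycles are unknotted.
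\end{proof}

\begin{lemma}
There is a gadget for {\rm(T)} whose list consists of single cycles and whose auxiliary conditions have type {\rm(Z)}.
\end{lemma}

\begin{proof}
Add a ring on the three cycles, list its eight cycles $K_\varepsilon$, and impose (Z) on the three pairs. A planar ring gives (G1), and Lemma~\ref{l:ring3} gives (G2).
\end{proof}

This completes the proof of Proposition~\ref{p:elim}.

\section{Reducing the Number of Systems to \boldmath$O(1)$}\label{s:constant}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii)]
Fix a set $S$ of nonnegative integers that is recursively enumerable but not decidable. Fix a system $\EE$ such that $S$ is the set of values of $z$ in its integer solutions. Let $G,\alpha,\beta$ and the conditions be as in Proposition~\ref{p:encode}. Given $n\ge3$, we construct a list of bounded length that can be untangled if and only if $n\in S$.

Subdivide $\beta$ by $3n$ new vertices, labeled cyclically by $\Z/3n\Z$, and add the edges $\{i,i+3\}$. These edges and $\beta$ form a quadrangulation of the torus with faces $(i,i+1,i+4,i+3)$. It is the quotient of the square grid by the lattice generated by $(3,-1)$ and $(0,n)$. The cycles
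\[
\mu=(0,1,2,3),\qquad \ell=(0,3,6,\ldots,3n-3)
\]
form a basis of the first homology of this torus, and $\beta$ is homologous to $n\mu+\ell$. We add the conditions (H) on $(\alpha,\mu)$ and (Z) on $(\alpha,\ell)$. Then we apply Proposition~\ref{p:elim}. The number of conditions does not depend on $n$, so we get a bounded number of systems.

Every face meets at most eight others. So the faces can be divided into at most nine classes of pairwise disjoint faces. For each class we list one more system, consisting of $\alpha$ and the boundaries of the faces in the class.

Suppose that the list is untangled. Then all face boundaries have linking number zero with $\alpha$, and so
\[
\lk(\alpha,\beta)=n\lk(\alpha,\mu)+\lk(\alpha,\ell)=\pm n .
\]
By Propositions~\ref{p:elim}(ii) and~\ref{p:encode}(ii), $n\in S$.

Conversely, let $n\in S$. Embed $G$ so that its conditions hold strongly and $(\alpha,\beta)$ is an $n$-coil. Draw the quadrangulation on the torus around $\alpha$ that contains $\beta$, with $\mu$ a meridian and $\ell$ a longitude of linking number zero. The two new conditions then hold strongly. The faces of one class are disjoint disks that avoid the unknot $\alpha$, so each of the additional systems is trivial. We perturb the new edges off the rest of $G$ and apply Proposition~\ref{p:elim}(i).
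\end{proof}

\section{Two Systems in a \boldmath$3$-Manifold}\label{s:manifold}

In this section we prove Theorem~\ref{t:manifold}. An embedded torus will play the role of a commutation relation. For $g,h\in\Z^2$, we write $g\parallel h$ if $g$ and $h$ are linearly dependent. Let $e_1,e_2$ be the standard basis.

We first translate $\EE$ into a system with unknowns in $\Z^2$. For every variable $p$ we take unknowns $X_p,Y_p$ and require
\[
X_p\parallel e_1,\qquad Y_p\parallel e_2,\qquad X_p+Y_p\parallel e_1+e_2 .
\]
This says that $X_p=(p,0)$ and $Y_p=(0,p)$ for an integer $p$. The equations $p=1$, $p+q=r$ and $pq=r$ become, respectively,
\[
X_p=e_1,\qquad X_p+X_q=X_r,\qquad e_1+Y_q\parallel X_p+Y_r .
\]
We introduce two new unknowns for the two sides of each relation $\parallel$, and we give each of the old unknowns a new partner. The system then has the following form. The unknowns are $g_1,h_1,\ldots,g_s,h_s$, we require $g_i\parallel h_i$ for all $i$, and certain integer linear combinations $\Lambda_1,\ldots,\Lambda_n$ of the unknowns and of $e_1,e_2$ must vanish.

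\begin{proof}[Proof of Theorem~\ref{t:manifold}]
Let $H$ consist of two solid tori joined by a $1$-handle. Let $\alpha_1,\alpha_2$ be their cores and $m_1,m_2$ their meridians. For $i=1,\ldots,s$, let $T_i$ be a torus with a homology basis $\gamma_i,\delta_i$. We obtain $M$ from $H$ and the products $T_i\times[0,1]$ by joining each $T_i\times\{1\}$ to $\partial H$ with a $1$-handle. Clearly $M$ embeds in $\R^3$.

In $\Lambda_j$, substitute $m_1,m_2,\gamma_i,\delta_i$ for $e_1,e_2,g_i,h_i$. Let $\beta_j$ be a simple closed curve representing the resulting homology class of the connected manifold $M\setminus(\alpha_1\cup\alpha_2)$. By general position, the $\beta_j$ can be chosen pairwise disjoint. All of this can be constructed algorithmically.

For an embedding of $M$ and a $1$-cycle $\gamma$ avoiding $\alpha_1\cup\alpha_2$, put
\[
L(\gamma)=(\lk(\gamma,\alpha_1),\lk(\gamma,\alpha_2)).
\]
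The meridian disks in $H$ show that, for suitable orientations of $\alpha_1$ and $\alpha_2$, we have $L(m_1)=e_1$ and $L(m_2)=e_2$.

Suppose that $L(\beta_j)=0$ for all $j$. The torus $T_i\times\{0\}$ separates $S^3$, and the connected set $H$ lies on one side of it. The other side is a compact orientable $3$-manifold bounded by a torus, so some nonzero class in $H_1(T_i;\Z)$ is null-homologous in it. This class lies in the kernel of $L$, and hence $L(\gamma_i)\parallel L(\delta_i)$. So $g_i=L(\gamma_i)$ and $h_i=L(\delta_i)$ solve the system.

Conversely, take a solution. The homomorphism $H_1(T_i;\Z)\to\Z^2$ with $\gamma_i\mapsto g_i$ and $\delta_i\mapsto h_i$ has rank at most one. So $H_1(T_i;\Z)$ has a basis $\mu_i,\ell_i$ with $\mu_i$ in the kernel. Let $v_i$ be the image of $\ell_i$.

Embed $H$ in the standard way, and choose disjoint knots $\kappa_i$ in its complement with $L(\kappa_i)=v_i$. Embed $T_i\times[0,1]$ as a thin shell around $\kappa_i$, with $T_i\times\{1\}$ on the outside, $\mu_i$ a meridian, and $\ell_i$ a longitude. Replacing $\mu_i$ with $-\mu_i$ if necessary, we can make the orientations of all pieces agree with one orientation of $M$. The region outside $H$ and the shells is connected, so we can add the $1$-handles. In this embedding $L(\gamma_i)=g_i$ and $L(\delta_i)=h_i$, and so $L(\beta_j)=0$ for all $j$.
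\end{proof}

\begin{thebibliography}{MSTW18}

\bibitem[BS88]{BS} J.~R. B\"uchi and S.~Senger. Definability in the existential theory of concatenation and undecidable extensions of this theory. \emph{Z. Math. Logik Grundlag. Math.}, 34:337--342, 1988.

\bibitem[CG24]{CiG} L.~Ciobanu and A.~Garreta. Group equations with abelian predicates. \emph{Int. Math. Res. Not.}, 2024.

\bibitem[CG83]{CG} J.~H. Conway and C.~McA. Gordon. Knots and links in spatial graphs. \emph{J. Graph Theory}, 7:445--453, 1983.

\bibitem[FL88]{FL} M.~R. Fellows and M.~A. Langston. Nonconstructive tools for proving polynomial-time decidability. \emph{J. ACM}, 35:727--739, 1988.

\bibitem[Foi02]{Foisy} J.~Foisy. Intrinsically knotted graphs. \emph{J. Graph Theory}, 39:178--187, 2002.

\bibitem[HLP99]{HLP} J.~Hass, J.~C. Lagarias, and N.~Pippenger. The computational complexity of knot and link problems. \emph{J. ACM}, 46:185--211, 1999.

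\bibitem[HJ07]{HJ} Y.~Huh and C.~B. Jeon. Knots and links in linear embeddings of $K_6$. \emph{J. Korean Math. Soc.}, 44:661--671, 2007.

\bibitem[KKM12]{KKM} K.~Kawarabayashi, S.~Kreutzer, and B.~Mohar. Linkless and flat embeddings in 3-space. \emph{Discrete Comput. Geom.}, 47:731--755, 2012.

\bibitem[Kin87]{Kin} S.~Kinoshita. On $\theta_n$-curves in $\R^3$ and their constituent knots. In \emph{Topology and Computer Science}, pages 211--216. Kinokuniya, 1987.

\bibitem[KY79]{KY} S.~Kojima and M.~Yamasaki. Some new invariants of links. \emph{Invent. Math.}, 54:213--228, 1979.

\bibitem[Mat93]{Mat} Yu.~V. Matiyasevich. \emph{Hilbert's Tenth Problem}. MIT Press, 1993.

\bibitem[MSTW16]{MSTW} J.~Matou\v{s}ek, E.~Sedgwick, M.~Tancer, and U.~Wagner. Untangling two systems of noncrossing curves. \emph{Israel J. Math.}, 212:37--79, 2016. arXiv:1302.6475.

\bibitem[MSTW18]{emb3} J.~Matou\v{s}ek, E.~Sedgwick, M.~Tancer, and U.~Wagner. Embeddability in the 3-sphere is decidable. \emph{J. ACM}, 65(1), Article~5, 2018.

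\bibitem[MTW11]{MTW} J.~Matou\v{s}ek, M.~Tancer, and U.~Wagner. Hardness of embedding simplicial complexes in $\R^d$. \emph{J. Eur. Math. Soc.}, 13:259--295, 2011.

\bibitem[Mil54]{Milnor} J.~Milnor. Link groups. \emph{Ann. of Math.}, 59:177--195, 1954.

\bibitem[MT97]{MT} T.~Motohashi and K.~Taniyama. Delta unknotting operation and vertex homotopy of graphs in $\R^3$. In \emph{Knots '96 (Tokyo)}, pages 185--200. World Scientific, 1997.

\bibitem[Neg01]{Negami} S.~Negami. Crossing numbers of graph embedding pairs on closed surfaces. \emph{J. Graph Theory}, 36:8--23, 2001.

\bibitem[Nik09]{Nik} R.~Nikkuni. A refinement of the Conway--Gordon theorems. \emph{Topology Appl.}, 156:2782--2794, 2009.

\bibitem[RST95]{RST} N.~Robertson, P.~Seymour, and R.~Thomas. Sachs' linkless embedding conjecture. \emph{J. Combin. Theory Ser. B}, 64:185--227, 1995.

\bibitem[Sac83]{Sachs} H.~Sachs. On a spatial analogue of Kuratowski's theorem on planar graphs: an open problem. In \emph{Graph Theory ({\L}ag\'ow, 1981)}, Lecture Notes in Math. 1018, pages 230--241. Springer, 1983.

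\bibitem[SS\v{S}03]{SSS} M.~Schaefer, E.~Sedgwick, and D.~\v{S}tefankovi\v{c}. Recognizing string graphs in NP. \emph{J. Comput. System Sci.}, 67:365--380, 2003.

\bibitem[TY01]{TY} K.~Taniyama and A.~Yasuhara. Realization of knots and links in a spatial graph. \emph{Topology Appl.}, 112:87--109, 2001.

\end{thebibliography}

\end{document}
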